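\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Sch}{\mathcal S}

\begin{document}

\title[Generic $C^2$ families of multimodal maps]{Almost every map in a generic $C^2$ family of multimodal maps is regular or stochastic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Palis conjecture for interval maps in the $C^2$ topology. At almost every parameter of a generic finite-dimensional $C^2$ family, with any number of critical points, finitely many physical measures describe almost all orbits, and each of them is absolutely continuous or sits on a periodic sink. In particular, solenoidal attractors of arbitrary combinatorics and wild attractors occur only on a null set of parameters.
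\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

Let $M=[-1,1]$. In this paper a multimodal map is a $C^1$ map $f\colon M\to(-1,1)$ with a finite critical set $\Crit\subset(-1,1)$, which is $C^2$ outside $\Crit$, and whose second derivative is bounded and, near each critical point, has constant sign and is bounded away from zero. For a $C^2$ map this says that the critical points are interior and nondegenerate. We call $f$ \emph{regular or stochastic} if
\begin{itemize}
\item[A.] all of its cycles are hyperbolic;
\item[B.] every critical point $c$ either converges to an attracting cycle or satisfies $\sum_n|Df^n(f(c))|^{-1}<\infty$;
\item[C.] there are finitely many ergodic probabilities, each absolutely continuous or carried by an attracting cycle, such that for Lebesgue almost every $x$ the averages $\frac1n\sum_{i<n}\delta_{f^i(x)}$ converge to one of them.
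\end{itemize}

Palis \cite{P} conjectured that, at almost every parameter of a generic $C^r$ family of one-dimensional maps, the attractors are sinks or carry absolutely continuous invariant probabilities. The second alternative cannot be dropped, by Jakobson's theorem \cite{J}, which holds for $C^2$ families (Tsujii \cite{T}).

With one critical point the conjecture is a theorem. Lyubich \cite{L} proved it for the quadratic family, Avila, Lyubich and de Melo \cite{ALM} for analytic families, and Avila and Moreira \cite{AM} for generic smooth families. For critical points of higher order see \cite{BSS,ALS}. These proofs rest on parapuzzles and on the fact that topological classes have codimension one.

Much less is known with several critical points. Hyperbolic maps are dense, by Shen \cite{Sh} in the $C^2$ topology and by Kozlovski, Shen and van Strien \cite{KSS} in general, but density gives no information on measure. Gao and Shen \cite{GS} described the typical parameters among those already known to be summable. Smania \cite{Sm} proved that solenoidal attractors with \emph{bounded} combinatorics have zero measure in generic analytic families, and asked about unbounded combinatorics; see Wang \cite{W} for the corresponding horseshoe. Here a solenoidal attractor is the intersection of nested cycles of intervals whose periods tend to infinity. To our knowledge, the regular or stochastic dichotomy for generic multimodal families was not known for any $r\ge2$. We prove it for $r=2$.

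\medskip
\noindent{\bf Theorem A.} {\it Let $\nu\ge1$. There is a residual set of $C^2$ maps $F\colon[0,1]^\nu\times M\to(-1,1)$ for which $F(t,\cdot)$ is regular or stochastic for Lebesgue almost every $t$.}
\medskip

The topology is the $C^2$ topology in the pair $(t,x)$. Nothing is assumed about the Schwarzian derivative or the number of critical points.

With several critical points, the obstacle is that one cannot compare phase and parameter at a deep scale of an arbitrary map. We make this comparison only at maps already known to be expanding. To produce such maps we use the following result, whose precise form is Theorem \ref{thmB}.

\medskip
\noindent{\bf Theorem B.} {\it Perturb a generic polynomial interval map by independent random bumps of width $2^{-k}$ and height at most a small multiple of $4^{-k}$, one for each critical point and each large $k$. For a suitable law of the bumps, the resulting map is almost surely regular or stochastic.}
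\medskip

Theorem A also answers, for $C^2$ families, the question on unbounded combinatorics, and it excludes wild attractors \cite{BKNS}.

\medskip
\noindent{\bf Theorem C.} {\it At almost every parameter of a generic $C^2$ family there is no solenoidal attractor, and no Cantor set is the omega-limit set of a positive measure set of points.}
\medskip

The heart of the paper is the Key Lemma (Theorem \ref{key}), which says that bounded geometry has probability zero. If it had positive probability, we could rescale at a density point of this event. The limit would be a smooth system in which no small perturbation makes a critical point converge to a sink, contradicting \cite{KSS}. So almost surely there are infinitely many scales at which all critical points have big geometry. At each of them the finer bumps have probability at least $1/2$ of producing a regular or stochastic map, and a zero-one law gives Theorem B. A Jakobson-type estimate then passes from the random family to an open set of $C^2$ families.

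Several ingredients have earlier sources. The division into big and bounded geometry, and $C^2$ perturbations in the first case, come from Blokh and Misiurewicz \cite{BM} and Shen \cite{Sh}. Density points are used in a related way in \cite{BSS,ALS}. Section \ref{real} contains versions of the real bounds of \cite{Sh} and of van Strien and Vargas \cite{SV}. We prove them because our random maps are not smooth enough at the critical points for those papers to apply. Section \ref{frames} combines backward contraction \cite{BRSS} with the binding argument of Benedicks and Carleson \cite{BC}. Section \ref{phys} follows Ara\'ujo, Luzzatto and Viana \cite{ALV}, and the transversality condition of Section \ref{fam} is Tsujii's.

Our bumps are small in $C^2$ but not in $C^r$ for $r>2$. So we do not settle the conjecture for smoother families or for the cubic family, and Theorem C does not contain the analytic results of \cite{Sm}.

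\section{Random perturbations at every scale.}\label{model}

\subsection{The model}
A polynomial $p\colon M\to(-1,1)$ is \emph{admissible} if it is multimodal, its cycles are hyperbolic, and no critical point is eventually periodic. Fix such a $p$, with $b$ critical points. Let $\mathcal E$ be the space of $C^3$ functions on $\mathbb R$ that are constant on $[-1,1]$ and vanish outside $(-4,4)$. We study the maps
\begin{equation}\label{noise}
f(x)=p(x)+\sum_{c\in\Crit}\ \sum_{k\ge k_0}4^{-k}\omega_{c,k}\bigl(2^k(x-c)\bigr),\qquad \omega_{c,k}\in\mathcal E,\quad \|\omega_{c,k}\|_{C^3}\le2\epsilon .
\end{equation}
At most two terms are nonconstant near a given noncritical point. So, with $d=\dist(x,\Crit)$, we have $|D^jf-D^jp|\le C\epsilon d^{2-j}$ for $j=1,2,3$. We assume that $\epsilon/\min_c|p''(c)|$ is below a small absolute constant and that $k_0$ is large. Then $f$ is multimodal, with the same critical points as $p$, and its Schwarzian derivative satisfies
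\begin{equation}\label{schw}
-Cd^{-2}\le \Sch f\le C-d^{-2}.
\end{equation}

Fix a smooth $\chi\in\mathcal E$ equal to $1$ on $[-2,2]$. Choose smooth $e_j\in\mathcal E$, $j\ge0$, with $\sum_j\|e_j\|_{C^4}\le\epsilon/2$, as follows. The first is $e_0=\epsilon_1\chi$, with $\epsilon_1>0$. The others include, for each open interval in $\{1<|z|<4\}$ with rational endpoints, a function $e$ which is nonzero exactly on that interval, and the function $ze(z)$.

Choose also finite \emph{alphabets} $0\in\mathcal A_1\subset\mathcal A_2\subset\cdots$ of smooth elements of $\mathcal E$ with $C^3$ norm at most $\epsilon$. We require that every $a\in\mathcal E$ with $\|a\|_{C^3}<\epsilon$, supported in an open interval $W$, be a $C^1$ limit of letters of $\bigcup_n\mathcal A_n$ supported in $W$. This is possible by smoothing and separability.

The \emph{random map with alphabet $\mathcal A_n$} is (\ref{noise}) with
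$$\omega_{c,k}=a_{c,k}+\sum_{j\ge0}\xi_{c,k,j}\,e_j .$$
All the variables are independent. The letter $a_{c,k}$ is uniform in $\mathcal A_n$, and $\xi_{c,k,j}$ has a density on $[-1,1]$ bounded by $1$. We call $k$ the \emph{level} of these variables.

\begin{lem}\label{hyp}
Almost surely all cycles of $f$ are hyperbolic.
\end{lem}
\begin{proof}
A neutral cycle of $f$, of period $q$, must meet an annulus $1<2^k|x-c|<4$, since otherwise it is a neutral cycle of $p$. Some pair $e,ze$ of this level affects exactly one point $x$ of the cycle. The pair $(f^q(x)-x,Df^q(x))$ is then a submersion in the two corresponding variables $\xi$. With the other variables fixed, neutral cycles of this kind occur only on countably many $C^1$ curves in the plane of these two. Apply Fubini's theorem to each of the countably many pairs.
\end{proof}

For $\mathcal C\subset\Crit$ and $\mathbf k=(k_c)_{c\in\mathcal C}$, let $\mathcal F_{\mathbf k}$ be generated by all the variables except those at $c\in\mathcal C$ of level greater than $k_c$. Cairoli's convergence theorem for bounded martingales in a product of independent filtrations \cite{C} gives the following.

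\begin{lem}[Density points]\label{dens}
For every event $X$, almost surely $\mathbb P(X\mid\mathcal F_{\mathbf k})\to1_X$ as $\min_ck_c\to\infty$.
\end{lem}

No relation between the $k_c$ is needed, so we may choose them according to the dynamics.

\subsection{Pullbacks}
A point is \emph{attracted} if it converges to a hyperbolic attracting cycle. We write $\Sigma(f)$ for the set of critical points that are not attracted. A \emph{trap} is a finite union $B$ of open intervals with $f(\overline B)\subset B$, such that $\overline B$ is attracted to finitely many cycles. The map $f$ is \emph{expanding off} $W$ if there are $\kappa>0$ and $\lambda>1$ with $|Df^n(x)|\ge\kappa\lambda^n$ whenever $x,\dots,f^{n-1}(x)\notin W$.

We use Ma\~n\'e's theorem \cite[Theorem III.5.1]{MS} in this form. If $W\supset\Crit$ is open and the cycles outside $W$ are hyperbolic, then finitely many of them are attracting. If none is, then $f$ is expanding off $W$.

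A \emph{chain} is a sequence of open intervals $T_0,\dots,T_s$ in which $T_i$ is a component of $f^{-1}(T_{i+1})$. We call $T_0$ a \emph{pullback} of $T_s$. The \emph{order} is the number of $i<s$ for which $T_i$ contains a critical point. Preimages are taken in a slightly larger interval than $M$, so $\partial M$ plays no role. An interval around a critical point is \emph{symmetric} if its endpoints have the same image. A symmetric open interval $I$ is \emph{nice} if the orbit of $\partial I$ never enters $I$.

Fix a trap $B_0$ for $p$ containing all its attracting cycles and attracted critical points. For large $k_0$ it is a trap for every $f$ in (\ref{noise}). An interval is \emph{small} if it is shorter than $\delta_0$ and not contained in $f^{-1}(B_0)$. We take $\delta_0$ so small that such an interval misses $B_0$.

\begin{lem}\label{start}
There are a smooth diffeomorphism $h$ and $\delta_0>0$ such that, for large $k_0$, every $f$ in (\ref{noise}) has the following properties.
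\begin{itemize}
\item[A.] $\Sch(h\circ f^n)(x)\le0$ whenever $f^n(x)\notin B_0$ and $Df^n(x)\neq0$.
\item[B.] A pullback of a small interval contains at most one critical point. If it contains one, then it is symmetric and $\Sch f\le\Sch h$ on it.
\item[C.] Every point of $\Sigma(p)$ lies in a nice interval shorter than $\delta_0/4$.
\end{itemize}
\end{lem}
\begin{proof}
By \cite[Theorem C]{SV} there is a neighborhood $W_0$ of $\Sigma(p)$ such that $\Sch p^{m+1}(x)<0$ whenever $p^m(x)\in W_0$. On orbit segments avoiding $W_0\cup B_0$ we have $f=p$, and expansion gives $\Sch f^m\le C_0(Df^m)^2$.

Cut an orbit just after each visit to $W_0$. Each complete piece has negative Schwarzian derivative. Indeed, either it is a piece of an orbit of $p$, or its visit is so close to $\Crit$ that $\Sch f<-C_0$ there. Hence $\Sch f^n\le C_0(Df^n)^2$, and A holds for $h(x)=\tanh(\sqrt{C_0}\,x)$.

The polynomial $p$ has no wandering intervals \cite{MS}, so its attracted and eventually periodic points together are dense. Their orbits stay away from $\Sigma(p)$. So for each $\delta>0$ there is a union $W$ of symmetric intervals around $\Sigma(p)$ such that the components of $\bigcup_{n\ge0}p^{-n}(W)$ are shorter than $\delta$. For large $k_0$ this union is the same for $f$, and its critical components are nice.

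Pull back a small interval until it first meets the middle half of a component of $W$. If $\delta_0$ is small, independently of $k_0$, expansion shows that up to then it is shorter than $\delta$, and that it then lies in $W$. So all its pullbacks are shorter than $\delta$. For small $\delta$ this gives B, by (\ref{schw}). The same construction with $\delta=\delta_0/4$ gives C.
\end{proof}

\section{Real bounds.}\label{real}

Here $f$ is any map of the form (\ref{noise}), and nice intervals are shorter than $\delta_0/4$. The letters $C$ and $\rho$ denote large and small positive constants. The letter $\theta$ denotes finite increasing functions on $(0,\infty)$ with $\theta(0+)=0$. These may change from line to line. They depend on $p$, $\epsilon$ and $k_0$, but not on the $\omega_{c,k}$.

The pullbacks of a nice interval $I$ are nested or disjoint. The components of $\bigcup_{n\ge0}f^{-n}(I)$ are the \emph{landing domains} of $I$, and $U_c(I)$ is the one containing $c$. The components of $I\cap\bigcup_{n\ge1}f^{-n}(I)$ are the \emph{return domains}. The one containing the critical point is the \emph{central} domain $\mathcal L(I)$. We call $I$ \emph{periodic} if $\mathcal L(I)=I$.

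If $T^\pm$ are the components of $T\setminus J$, the hyperbolic length of $J$ in $T$ is
$$\ell(J,T)=\log(1+|J|/|T^-|)+\log(1+|J|/|T^+|).$$
Diffeomorphisms with nonpositive Schwarzian derivative do not decrease $\ell$. Put $\ell^*(J,T)=\ell(hJ,hT)$, which is comparable to $\ell(J,T)$. A nice interval $I$ is \emph{$\eta$-nice} if $\ell(J,I)\le\eta$ for all its return domains $J$. A map $g$ is \emph{tame} on $T$ if
$$\sup_{A'}|Dg|\le C\,(|A'|/|A|)^C\,|g(A)|/|A|\quad\text{for all intervals }A\subset A'\subset T.$$

\begin{lem}\label{order}
Let $T_i'\subset T_i$, $0\le i\le s$, be two chains of pullbacks of small intervals, where $(T_i)$ has order at most $N$. Then $\ell(T_0',T_0)\le\theta(\ell(T_s',T_s))$, with $\theta$ depending on $N$. Each $f^{j-i}$, $i<j\le s$, is tame on $T_i'$, with a constant depending on $N$ and on a bound for $\ell(T_s',T_s)$.
\end{lem}
\begin{proof}
The chain consists of at most $N$ quadratic folds and $N+1$ diffeomorphisms. By Lemma \ref{start}.A the Koebe principle \cite[Section IV.1]{MS} applies to the latter. Both assertions hold for each factor and pass to compositions of bounded length.
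\end{proof}

\begin{lem}\label{count}
Let $x$ be recurrent and let $T_0,\dots,T_s$ be a chain with $x\in T_0$ and $T_s$ small. Its order is at most $b\cdot\#\{0\le l\le s\colon f^l(x)\in\overline{T_s}\}$.
\end{lem}
\begin{proof}
Suppose that $T_i$ and $T_j$, $i<j$, contain the same critical point. They are nested. We claim that $f^i(x)\in\overline{T_j}$. This is clear if $T_i\subset T_j$. Otherwise $f^{j-i}(T_i)\subset T_j\subset T_i$, and the claim holds because $f^i(x)$ is recurrent for $f^{j-i}$. So $f^{s-j+i}(x)\in\overline{T_s}$. Now take, for each critical point, the largest possible $j$.
\end{proof}

\begin{lem}\label{tame}
There is $\rho_0>0$ with the following property. Let $I\ni c$ be nice and let $J$ be a return domain, with chain $J=J_0,\dots,J_s=I$. Suppose that $|J|\ge|I|/4$, that $\dist(J,\partial I)\le\rho_0|I|$, and that $\overline J$ contains a recurrent point. Then each $f^{j-i}$, $i<j\le s$, is tame on the concentric interval $(1+\rho)J_i$. In particular $R=f^s$ satisfies
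\begin{equation}\label{der}
|DR(x)|\le C|x-c|/|I|\quad\text{on }J.
\end{equation}
\end{lem}
\begin{proof}
The intervals $J_1,\dots,J_s$ are disjoint. Let $J_k$ be the shortest, and let $T_i\supset J_i$ be the chain ending in $T_k=2J_k$. The closure of $T_k$ meets at most three of $\overline{J_1},\dots,\overline{J_s}$. So this chain has bounded order by Lemma \ref{count}, and $\ell(J,T_0)\le C$. Let $T$ be the union of $T_0$ and its mirror image about $c$. If $\rho_0$ is small, then $I\cup T\supset(1+\rho)I$.

We claim that $T$ contains boundedly many $J_l$. Suppose that $J_l\subset T$ contains no critical point, and let $l^*>l$ be the first index for which $J_{l^*}$ contains one. Then $J_{l+j}\subset T_j$ for $1\le j\le\min(k,l^*-l)$. Since $T_k$ does not contain $J_{l+k}$, we have $l^*-l<k$, and $T_{l^*-l}$ contains a critical point. There are boundedly many choices for $l^*$ and for $l^*-l$, which proves the claim.

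By Lemma \ref{count} the pullback of $(1+\rho)I$ along $J_0,\dots,J_s$ has bounded order. Lemma \ref{order} gives tameness on the pullbacks of $(1+\rho/2)I$, and shows that they contain definite neighborhoods of the $J_i$. Finally $|Df^{s-1}|\le C|I|/|J_1|\le C/|I|$ on $J_1$, which gives (\ref{der}).
\end{proof}

\begin{lem}\label{scales}
Let $I$ be a nice interval around $c\in\Sigma(f)$. For every $r\le|I|$ there is a nice interval around $c$ with length in $[\rho r,r]$.
\end{lem}
\begin{proof}
Niceness is a closed condition, so there is a smallest nice interval of length at least $r$. Hence it suffices to find a nice $I'\subsetneq I$ with $|I'|\ge\rho|I|$. For $x\in\overline I$ let $\|x\|$ be the length of the symmetric interval with endpoint $x$, divided by $|I|$. Call $x$ nice if this interval is nice.

Suppose that no $x\in I$ with $\|x\|\ge\rho$ is nice. All these points return to $I$. So they lie in a return domain $J$ and its mirror image, where possibly $J=I$. The branch $R$ fixes an endpoint of $I$. We take $J$ adjacent to that endpoint, and (\ref{der}) holds.

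Let $a$ be the inner endpoint of $J$, or $a=c$ if $J=I$. Then $\|R(a)\|\ge\rho_1$, with $\rho_1$ independent of $\rho$. In the first case $R(a)\in\partial I$, and in the second (\ref{der}) would otherwise make $c$ attracted. So, if $\rho$ is small, $\|R(x)\|>\|x\|$ for $x\in J$ with $\|x\|\le\rho$. A point of $J$ with $\|R(x)\|=\|x\|$ is nice. If there is no such point, then $\|R(x)\|>\|x\|$ on all of $J$, and every point of $J$ is nice. Both cases contradict our assumption.
\end{proof}

\begin{lem}\label{macro}
Let $J\subset I$ be nice intervals around $c\in\Sigma(f)$, and let $J'\subset I'$ be landing domains of $J$ and $I$. Then $\ell(J',I')\le\theta(\ell(J,I))$.
\end{lem}
\begin{proof}
Let $J'=J_0,\dots,J_s=J$ be the chain of first landing. Its intervals are disjoint. Let $G_i\supset J_i$ be the landing domains of $I$. Call $i$ critical if $G_i$ contains a critical point, and put $\ell_i=\ell^*(J_i,G_i)$. If $i<i'$ are consecutive critical indices, then $f^{i'-i-1}\colon G_{i+1}\to G_{i'}$ is a diffeomorphism, so $\ell(J_{i+1},G_{i+1})\le\ell_{i'}$.

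Suppose that $J_i$ is at distance at least $\rho|G_i|$ from the critical point $c'\in G_i$. Let $H\subset G_i$ be the component of $f^{-1}(G_{i+1})\setminus\{c'\}$ containing $J_i$. Then $f(H)$ is $G_{i+1}$, possibly cut at $f(c')$. The cut increases the hyperbolic length of $J_{i+1}$ by at most $|J_{i+1}|/\dist(J_{i+1},f(c'))$. Since $\Sch(f\circ h^{-1})\le0$ on $h(H)$,
\begin{equation}\label{cut}
\ell_i\le\ell^*(J_i,H)\le\ell_{i'}+C|J_i|/|G_i|,
\end{equation}
where $C$ depends on $\rho$. There are at most $b$ distinct critical $G_i$, so by disjointness the error terms have bounded sum.

If $J_i$ misses the middle half of $G_i$, use (\ref{cut}). If $J_i\subset\frac34G_i$, then $\ell_i\le C$. At most $2b$ critical indices remain, and for them Lemma \ref{order} gives $\ell_i\le\theta(\ell_{i'})$. So $\ell(J',I')$ is bounded in terms of $\ell(J,I)$.

If $\ell(J,I)$ is small, Lemma \ref{scales} gives many nested nice intervals between $I$ and $J$, each at most a quarter of the previous one. By the first part, each of their landing domains around $J'$ has bounded hyperbolic length in the previous one. So $\ell(J',I')$ is small.
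\end{proof}

A \emph{child} of a nice interval $I\ni c$ is a pullback $Y\ni c$ by a positive iterate, whose chain has order at most $2b$ and contains $c$ only at its two ends. The central domain is a child.

\begin{cor}\label{child}
If $c\in\Sigma(f)$, a child $Y$ of $I\ni c$ is $\theta(\ell(Y,I))$-nice.
\end{cor}
\begin{proof}
Let $m$ be the length of the chain. Its intermediate intervals miss $Y$, since otherwise they would contain $Y$ and hence $c$. So $f^m$ maps each return domain of $Y$ into a landing domain of $Y$ inside $I$. Apply Lemmas \ref{macro} and \ref{order}.
\end{proof}

\begin{lem}\label{dich}
Let $c\in\Sigma(f)$ be recurrent. Let $I\ni c$ be nice, and suppose that every critical orbit meeting $\overline I$ accumulates on $c$. There is a nice $I'\subset I$, with $|I'|\ge\rho|I|$, which is periodic or satisfies $\ell(\mathcal L(I'),I')\le C$.
\end{lem}
\begin{proof}
Put $I_j=\mathcal L^j(I)$ and fix a small $\eta>0$. It suffices to find $I'$ periodic or with $|\mathcal L(I')|\le(1-\eta)|I'|$. If $I$ itself does not work, Lemma \ref{tame} applies to the central branch $R$. Since $c$ is not attracted, (\ref{der}) gives $|R(c)-c|\ge\rho|I|$.

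Suppose that $R(c)\in I_j$ for all $j$. The interior $I'$ of $\bigcap_jI_j$ is nice, and $R(\overline{I'})\subset\overline{I'}$. No critical orbit hits $\partial I'$, so $I'$ is periodic.

Otherwise let $m$ be least with $R(c)\notin I_m$. Then $|I_{m-1}|\ge\rho|I|$, and $R$ is also the central branch of $I_{m-1}$. If neither $I_{m-1}$ nor $I_m$ works, then $R$ maps $I_{m+1}$ into a component of $I_{m-1}\setminus I_m$, of length at most $2\eta|I_{m+1}|$. By Lemma \ref{tame}, $|DR|\le C\eta$ on $(1+\rho)I_m$. For small $\eta$ the map $R$ contracts this interval into itself. Then $c$ is attracted, a contradiction.
\end{proof}

\section{Bounded geometry has probability zero.}

The \emph{class} of a recurrent $c_0\in\Sigma(f)$ is the set of critical points $c\in\omega(c_0)$ with $c_0\in\omega(c)$. It is contained in $\Sigma(f)$. We say that $c_0$ has \emph{$\Lambda$-bounded geometry} if $|Y|\ge|I|/\Lambda$ for every sufficiently short nice interval $I\ni c_0$ and every child $Y$ of $I$.

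\begin{thm}[Key Lemma]\label{key}
Fix $\Lambda$. If $n$ is large, then for the random map with alphabet $\mathcal A_n$, almost surely no recurrent point of $\Sigma(f)$ has $\Lambda$-bounded geometry.
\end{thm}

We use the following theorem \cite[Theorem 2]{KSS}: every $C^3$ map of a compact interval is a $C^3$ limit of maps all of whose critical points are attracted.

\begin{proof}
Suppose that the statement fails for infinitely many $n$. We pass to subsequences freely, and constants may now depend on $\Lambda$, but not on $n$. By countable additivity and Fubini's theorem we can fix $c_0$, a set $\mathcal C\ni c_0$, numbers $\delta_n>0$ and, for each $n$, the values of all the $\xi$ and of the letters outside $\mathcal C$, so that the following holds. The remaining letters have a set $X_n$ of positive probability on which
\begin{itemize}
\item[-] $c_0\in\Sigma(f)$ is recurrent and has class $\mathcal C$;
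\item[-] $|Y|\ge|I|/\Lambda$ for all children $Y$ of nice intervals $I\ni c_0$ with $|I|<\delta_n$;
\item[-] a critical orbit which comes $\delta_n$-close to $c_0$ accumulates on $c_0$, and a critical point $\delta_n$-close to $\omega(c_0)$ belongs to $\omega(c_0)$.
\end{itemize}
We consider only nice intervals $I\ni c_0$ so short that their critical landing domains are shorter than $\min(\delta_n,\delta_0/4)$. Lemma \ref{macro} allows this. Call an open interval \emph{visited} if it meets $\omega(c_0)$, or equivalently the orbit of $c_0$. A critical point in a visited landing domain belongs to $\mathcal C$.

For $c\in\mathcal C$ let $G_c(I)$ be the landing domain containing $f(c)$. We record an observation:
\begin{itemize}
\item[$(*)$] If another map (\ref{noise}) equals $f$ outside $\bigcup_{c\in\mathcal C}U_c(I)$ and sends each $c\in\mathcal C\setminus\{c_0\}$ into $G_c(I)$, then $I$ is nice for it and has the same landing domains.
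\end{itemize}

\medskip
\noindent{\it Step I (Consequences of bounded geometry).} Let $f\in X_n$, and let $I\subset I^+$ be nice, with $\tau|I^+|\le|I|\le|I^+|/4$. Then, for $c\in\mathcal C$,
\begin{equation}\label{ratio}
|U_c(I^+)|\le C_\tau|U_c(I)|,\qquad |G_c(I)|\le C\dist(f(c),\partial G_c(I^+))\le C_\tau|U_c(I)|^2 .
\end{equation}
For the first inequality let $c\ne c_0$. The landing domain of $U_c(I)$ containing $c_0$ is a child of $I$. By Lemma \ref{macro} at $c$, this child would be much shorter than $I^+$ if $U_c(I)$ were much shorter than $U_c(I^+)$. The second inequality is Lemma \ref{macro}. The third holds because $f(U_c(I^+))$ reaches $\partial G_c(I^+)$.

Next, \emph{a $C$-nice interval $I$ has a bounded number of visited return domains}. Indeed, pull back a visited noncentral domain along the first entry of $c_0$ into it. This gives a child of $I$, and different domains give chains of different lengths. If $Y$ and $Y'$ are such children, with chains of lengths $m<m'$, then $f^m(Y')$ lies in a return domain. So $\ell(Y',Y)\le C$ by Lemma \ref{order}. The children therefore shrink geometrically, while each has length at least $|I|/\Lambda$.

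Finally, by Lemmas \ref{scales} and \ref{dich} and Corollary \ref{child}, at every small scale there is a nice interval of comparable length which is periodic or $C$-nice. Among three nested ones we find a pair $I\subset I^+$ such that
\begin{equation}\label{pair}
\rho|I^+|\le|I|\le|I^+|/4,\quad\text{and either $I$ is periodic or both are $C$-nice.}
\end{equation}

\medskip
\noindent{\it Step II (A long run of zero letters).} Let $\beta_n\ge n$ bound the $C^4$ norms in $\mathcal A_n$. By Lemma \ref{macro} there is $\tau_n$ such that, whenever $|I|\le\tau_n|I^0|$, the landing domains of $I$ have hyperbolic length at most $1/\beta_n$ in those of $I^0$.

By Lemma \ref{dens} and Egorov's theorem, $\mathbb P(X_n\mid\mathcal F_{\mathbf k})\to1$ uniformly on a set $X_n'\subset X_n$ of positive probability. Take $f\in X_n'$ at which $\mathbb P(X_n'\mid\mathcal F_{\mathbf k})\to1$, and a very short nice interval $I^0$ for $f$. Choose $k_c^0$ so that $2^{-k_c^0}$ is comparable to, and a sufficiently small fraction of, $|U_c(I^0)|$. For $c\ne c_0$, (\ref{ratio}) shows that $f(c)$ is at distance at least $\rho|U_c(I^0)|^2$ from $\partial G_c(I^0)$. So by $(*)$ the letters of levels $k>k_c^0$ do not affect the landing domains of $I^0$.

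Let $N_n$ be given. If $I^0$ is short enough, some $f_n\in X_n'$ has the same letters as $f$ up to level $k_c^0$ and the letter $0$ at the next $N_n$ levels, for all $c\in\mathcal C$. Choose a pair $I_n\subset I_n^+$ as in (\ref{pair}) for $f_n$, with $\rho\tau_n|I^0|\le|I_n|\le\tau_n|I^0|$. Let $r_c=2^{-k_c}$ be the least power of $2$ with $U_c(I_n)\subset(c-r_c,c+r_c)$. By (\ref{ratio}), $k_c-k_c^0$ is bounded in terms of $n$ only. Taking $N_n$ large, and then $I^0$ short, we obtain:
\begin{itemize}
\item[(a)] $f_n$ has the letter $0$ at all levels $k_c^0<k\le k_c+n$;
\item[(b)] every choice of letters at the levels $k_c\le k\le k_c+n$, $c\in\mathcal C$, occurs in a map of $X_n$ which has the same letters as $f_n$ at the lower levels.
\end{itemize}
Property (b) comes from the uniform convergence on $X_n'$.

\medskip
\noindent{\it Step III (Compactness of the branches).} A \emph{gap at $c$} is a landing domain $G$ of $I_n$ which meets $f_n(U_c(I_n))$, and whose chain avoids the domains $U_{c'}(I^0)$ with $c'\notin\mathcal C$. Visited domains satisfy the last condition. Let $G=J_0,\dots,J_s=U_{c'}(I_n)$ be the chain up to its first critical interval. Then $\Phi_G=f_n^s\colon G\to U_{c'}(I_n)$ is a diffeomorphism.

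We first show that $\Phi_G$ is tame. If $I_n$ is periodic this is Lemma \ref{tame}. Otherwise use the notation of the proof of Lemma \ref{macro} for the pair $I_n\subset I_n^+$. By (\ref{ratio}), inequality (\ref{cut}) holds at every critical index $i<s$. Among any $b$ consecutive critical indices there is one with $G_i=I_n^+$. At such an index $H$ lies in a return domain of the $C$-nice interval $I_n^+$, so $\ell_i\le(1-\rho)\ell^*(J_i,H)$. Summing a geometric series gives $\sum\ell_i\le C$ over the critical indices.

By the Koebe principle, the passage arriving at a critical index $i$ contributes at most $C\ell_i$ to the logarithm of the distortion. The step at $i$ contributes at most $C|J_i|/|G_i|$. So $\Phi_G$ has bounded distortion.

Now parametrize $U_{c'}(I_n)$ affinely by $(0,1)$, and let $\phi_j\colon(0,1)\to J_j$ be the inverse branches. We work on a fixed compact subinterval, where the Koebe principle gives $|\phi_j''|\le C|\phi_j'|\le C|J_j|$. We have
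$$\Sch\phi_0=-\sum_{j<s}(\Sch f_n\circ\phi_j)(\phi_j')^2 .$$
Put $\sigma=\sum_{j<s}(\phi_j'/\dist(\phi_j,\Crit))^2$. By (\ref{schw}) and disjointness, $\sigma\le\Sch\phi_0+C$. Since $\Sch\phi_0\le(\phi_0''/\phi_0')'$, the integral of $\sigma$ is bounded. Each term of $\sigma$ varies by a bounded factor, so $\sigma\le C$, and hence $|\Sch\phi_0|\le C$.

Where the nonzero letters contribute only constants, $|(\Sch f_n)'|\le Cd^{-3}$. Elsewhere $|(\Sch f_n)'|\le C\beta_nd^{-3}$. By (a), an interval $J_j$ meeting the latter region either lies in a noncritical landing domain of $I^0$, or lies in some $U_c(I^0)$ and reaches distance $2^{-k_c^0}$ from $c$. In both cases $\beta_n|J_j|\le C\dist(J_j,\Crit)$, by the choice of $\tau_n$. Differentiating the sum therefore gives $|(\Sch\phi_0)'|\le C\sigma\le C$.

So the affinely normalized maps $\Phi_G$ form a precompact family. Each limit is a homeomorphism of closed intervals and a $C^3$ diffeomorphism of their interiors.

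\medskip
\noindent{\it Step IV (The limit systems).} Rescale by $r_c$ around $c$ and by $r_c^2$ around $f_n(c)$. The rescaled gaps are bounded, by (\ref{ratio}). List them by decreasing length and take a diagonal subsequence. The intervals $U_c(I_n)$ converge to intervals $U_c\ni0$. At each $c$ we obtain countably many disjoint limit gaps $G$, with maps $\Phi_G\colon G\to U_{c'}$, and all other gaps shrink to points. The rescaled folds converge in $C^1$ to
$$Q_c(z)=\tfrac12p''(c)z^2+\sum_{i\ge0}4^{-i}\bigl(w_{c,i}(2^iz)-w_{c,i}(0)\bigr),\qquad w_{c,i}\in\mathcal E,\quad\|w_{c,i}\|_{C^3}\le\epsilon/2 .$$

Fix a small $\epsilon'>0$, and then a large $i_0$. For $u=(u_c)_{c\in\mathcal C}$ put
$$Q_c^u(z)=Q_c(z)-\sum_{i\ge i_0}4^{-i}w_{c,i}(2^iz)+u_c(z).$$
Let $\mathcal U$ be the set of $u$ such that each $u_c$ has compact support in $U_c$, $u_c'(0)=0$, $\|u_c\|_{C^3}<\epsilon'$, and $Q_c^u(0)$ is interior to $Q_c(U_c)$. It is nonempty for large $i_0$, and the maps $Q_c^u$ are $C^3$. Define
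$$g_u=\Phi_G\circ Q_c^u\quad\text{on }(Q_c^u)^{-1}(G)\subset U_c .$$
This is a $C^3$ map on an open subset of the disjoint union of the $U_c$. For $c\ne c_0$ it is defined on all of $U_c$.

We claim that for each $u\in\mathcal U$ there are $f_n^u\in X_n$, equal to $f_n$ outside $\bigcup_cU_c(I_n)$, whose rescaled folds converge to $Q_c^u$ in $C^1$. Fix $i_1$ so that $\chi(2^{i_1}z)$ is supported in $U_c$. With $\psi(z)=\chi(z)-\chi(2z)$ and $\tilde u=u_c-u_c(0)\chi(2^{i_1}\cdot)$, we have
$$u_c(z)=u_c(0)\chi(2^{i_1}z)+\sum_{i\ge0}\psi(2^iz)\tilde u(z).$$
Since $\tilde u(0)=\tilde u'(0)=0$, it follows that $Q_c^u-Q_c=\sum_i4^{-i}a_i(2^iz)$. Here $a_i\in\mathcal E$ has norm at most $\epsilon/2+C\epsilon'<\epsilon$, and each term is supported in $U_c$. Approximate a slowly increasing number of the $a_i$ by letters, take the letter $0$ for the remaining $i\le n$, and use (b). The levels beyond $k_c+n$ contribute $O(2^{-n})$ in $C^1$. This proves the claim.

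By $(*)$, $f_n^u$ has the same landing domains as $f_n$. If $I_n$ is periodic for $f_n$, it is so for $f_n^u$. If it is $C$-nice, it remains so with a larger constant, since both folds are quadratic up to bounded factors. Finite orbits of $g_u$ are limits of orbits of $f_n^u$, and hyperbolic attracting cycles persist under $C^1$ convergence. Since $f_n^u\in X_n$,
\begin{equation}\label{nosink}
\text{no critical point of $g_u$ is attracted, for any }u\in\mathcal U .
\end{equation}

\medskip
\noindent{\it Step V (The critical orbits cannot escape).} We find $u_0\in\mathcal U$ and a compact subset $\Omega$ of the domain of $g_{u_0}$ which contains the entire critical orbits of $g_u$, for all $u$ near $u_0$.

Suppose first that the $I_n$ are periodic, and take any $u_0$. Let $R$ be the return map of $f_n^u$ to $I_n$. Each branch of $g_u$ sends interior to interior and boundary to boundary. So the turning points and turning values of $R$ lie in a closed symmetric interval $P$ at a definite rescaled distance from $\partial I_n$, uniformly for $u$ near $u_0$. If $R(\partial P)\in P$, then $P$ is invariant. If not, monotonicity shows that $I_n\setminus P$ is invariant, and the recurrent orbit of $c_0$ never enters it. In both cases $\omega(c_0)\cap I_n\subset P$, and we obtain $\Omega$ in the limit.

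Now suppose that the $I_n$ are $C$-nice. We first show that a critical orbit of $g_u$ cannot reach a point $z\in U_{c_0}$ for which $Q^u_{c_0}(z)$ lies outside the closure of the union of the limit gaps.

If it did, all the visited return domains of $f_n^u$ near $z$ would shrink to points. By Step I there are boundedly many of them, and one converges to $z$. So there is an interval $T\ni z$ such that all those meeting $\overline T$ converge to $z$. Pull back $T$ along the first entry of $c_0$ into $\overline T$ at a positive time. The pullback lies in $I_n$, and by Lemma \ref{count} its order is at most $2b$. Let $J$ be the return domain entered. By Lemma \ref{order} the pullback of $J$ around $c_0$ has length $o(|I_n|)$. This pullback, or $J$ itself if $J$ is central, is a child of $I_n$. This contradicts $f_n^u\in X_n$.

By Step I the critical orbits of $g_u$ use a bounded number of limit gaps. Choose $u_0$ maximizing this number, and let $\mathcal G$ be the set of gaps it uses. For $u$ near $u_0$ all these gaps are still used, so no other gap is. By $C$-niceness, their closures miss $Q_{c_0}(\partial U_{c_0})$.

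Suppose that, for such a $u$, a critical orbit stops at $z$, because $y=Q_{c_0}^u(z)$ lies in no gap. The point $z$ does not occur earlier in this orbit. So a small change of $u$ near $z$ moves $y$ freely and leaves the earlier orbit unchanged. If $y$ is not an endpoint of a gap in $\mathcal G$, we can move it into a new gap or out of the closure of the union of all gaps. Both are impossible. If $y$ is an endpoint of $G\in\mathcal G$, move it slightly into $G$. The orbit then returns very close to $\partial U_{c_0}$ and stops there, and we are in the previous case.

So the critical orbits are infinite and use only gaps in $\mathcal G$. They therefore stay away from the boundaries of the $U_c$, and hence from the boundaries of the branches of $g_u$. This gives $\Omega$.

\medskip
\noindent{\it Step VI (Creating a sink).} Place the $U_c$ disjointly in an interval. Extend $g_{u_0}$ from a neighborhood of $\Omega$ to a $C^3$ map of this interval. By \cite{KSS} there is $\tilde g$, arbitrarily close in $C^3$, whose critical points are all attracted. After a smooth conjugacy close to the identity, $\tilde g$ has the same critical points as $g_{u_0}$ near $\Omega$.

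Multiply $\Phi_G^{-1}\circ\tilde g-Q_c^{u_0}$ by a fixed cutoff function equal to $1$ near $\Omega$, and add the result to $u_0$. We get $u\in\mathcal U$ near $u_0$ with $g_u=\tilde g$ near $\Omega$. By Step V the critical orbits of $g_u$ stay in $\Omega$. So they are orbits of $\tilde g$, and they converge to attracting cycles in $\Omega$. This contradicts (\ref{nosink}).
\end{proof}

\section{Frames and induced expansion.}\label{frames}

\subsection{Frames}
Let $f$ be multimodal. Given $\Sigma\subset\Crit$ and radii $r_c$, put $V_c(r)=(c-rr_c,c+rr_c)$ and $V(r)=\bigcup_{c\in\Sigma}V_c(r)$. These data and a trap $B$ form a \emph{$(K,L)$-frame} if the following hold.
\begin{itemize}
\item[F1.] $B\supset\Crit\setminus\Sigma$, the closures of $B$ and $V(2)$ are disjoint, and $f$ is expanding off $B\cup V(1/2)$.
\item[F2.] The $V_c(3)$ are disjoint. On each of them $f''$ has constant sign and $1/K\le|f''|\le K$.
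\item[F3.] If $x,\dots,f^{m-1}(x)\notin V(1/2)$ and $f^m(x)\in\overline{V_{c'}(2)}$, with $m\ge0$, then
$$r_{c'}|D^2f^m(x)|\le|Df^m(x)|^2/L .$$
If in addition $x\in f(\overline{V_c(2)})$, then $r_c^2|Df^m(x)|\ge Lr_{c'}$.
\end{itemize}
We take the radii and the endpoints of $B$ rational.

\begin{prop}\label{exist}
There is $K$, depending only on bounds for the $|p''(c)|^{\pm1}$, such that for every $L$ there is $\Lambda$ with the following property. Let $f$ be as in (\ref{noise}). Suppose that its cycles are hyperbolic and that no recurrent point of $\Sigma(f)$ has $\Lambda$-bounded geometry. Then $f$ has $(K,L)$-frames with $\Sigma=\Sigma(f)$ and arbitrarily small radii. They are also frames for every map (\ref{noise}) equal to $f$ outside $V(1/2)$.
\end{prop}
\begin{proof}
Let $L'\gg L$. We first find radii such that
\begin{equation}\label{bc}
\text{every pullback of $V_{c'}(L')$ by a positive iterate which contains $c\in\Sigma$ lies in $V_c(1/L')$.}
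\end{equation}

Consider the class of a recurrent point $c_0$. By Corollary \ref{child} there are arbitrarily short $\eta$-nice intervals $Y\ni c_0$, where $\eta\to0$ as $\Lambda\to\infty$. List the class as $c_0,c_1,\dots$ by increasing landing time $m_i$ in $Y$. Take $r_{c_i}$ close to $\lambda_i|U_{c_i}(Y)|$, where $\lambda_0\ll\lambda_1\ll\dots\ll1/L'$ are constants.

Let $P\ni c_i$ be a pullback of $V_{c_j}(L')$ by $f^m$. If $m+m_j=m_i$, then $j<i$, and Lemma \ref{order} gives $|P|\le\theta(L'\lambda_j)|U_{c_i}(Y)|$. Otherwise $f^{m_i}(P)$ lies in a return domain of $Y$, and $|P|\le\theta(\eta)|U_{c_i}(Y)|$. Choosing the $\lambda_i$, and then $\Lambda$, gives (\ref{bc}) within the class.

Regard each nonrecurrent point of $\Sigma$ as a class of its own. Order the classes so that the orbit closure of a point contains no point of an earlier class. With small radii, a pullback from an earlier class then contains no point of a later one. Likewise a pullback from a nonrecurrent point does not contain that point. Choose the radii class by class, each time much smaller. By Lemmas \ref{scales} and \ref{macro}, pullbacks from a later class are as short as we wish. This proves (\ref{bc}). We also take the radii so small that the attracted critical orbits avoid $\overline{V(L')}$.

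In the situation of F3, (\ref{bc}) shows that the pullback of $V_{c'}(L')$ along the orbit of $x$ is diffeomorphic. The Koebe principle gives the first inequality of F3. It also shows that the pullback contains the ball of radius $\rho L'r_{c'}/|Df^m(x)|$ around $x$. If $|x-f(c)|\le10Kr_c^2$, this radius is at most $20Kr_c^2$, since otherwise the next pullback would contain $V_c(1)$. This gives the second inequality, also after a change of $f$ inside $V(1/2)$.

By F3 a cycle which avoids $V(1/2)$ and meets $\overline{V(2)}$ is repelling. Let $B$ be a small trap around the attracted critical orbits and the finitely many attracting cycles outside $V(1/2)$. Ma\~n\'e's theorem gives F1, and F2 is clear.
\end{proof}

\subsection{Expansion in a frame}
Fix a multimodal map with a $(K,L)$-frame. The results of this subsection hold for $L\ge L_0(K)$.

Let $z_0\in V_c(1)$ and $y=f(z_0)$. Let $z_j=f^{m_j}(y)\in V_{c_j}(1)$, $j\ge1$, be the successive visits of the orbit of $y$ to $V(1)$, and put $c_0=c$. Define
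$$d_j=\frac{|z_j-c_j|}{r_{c_j}},\qquad D_j=\frac{r_c^2}{r_{c_j}}|Df^{m_j}(y)|,\qquad A_j=\sum_{i=1}^j\frac{D_i}{d_i}.$$
Let $\Delta_{j,n}$ be the modulus of the derivative of the iterate from $z_j$ to $z_n$, multiplied by $r_{c_j}/r_{c_n}$. Then
$$D_1\ge L,\qquad \Delta_{j,j+1}\ge Ld_j/K,\qquad\Delta_{0,n}\ge d_0D_n/K,\qquad\Delta_{j,n}=D_n/D_j\quad(j\ge1).$$

\begin{lem}\label{shadow}
There is a small $\varsigma=\varsigma(K)>0$ with the following property. Suppose that $|y'-y|\le\tau r_c^2$ and $\tau(A_{n-1}+D_n)\le\varsigma$. Then each $f^{m_j}$, $j\le n$, has distortion at most $2$ on $[y,y']$. At all other times before $m_n$ the orbit of $y'$ is outside $V(1/2)$.
\end{lem}
\begin{proof}
Move $y'$ away from $y$. As long as the conclusions hold, the image of the segment at time $m_j$ has length at most $2\tau D_jr_{c_j}$. By F2 and F3 the distortion is then at most $\exp(C\tau(A_{n-1}+D_n))<2$. If at another time the image touched $\overline{V(1/2)}$, it would contain a component of $V(1)\setminus\overline{V(1/2)}$. By F3 its length at the next time $m_j$ would be at least $Lr_{c_j}/4K$, which is too large. So neither conclusion can be the first to fail.
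\end{proof}

For dyadic $r\le1/2$, we say that $(H_r)$ \emph{fails at $c\in\Sigma$} if there are $m\ge0$ and $c'\in\Sigma$ such that $v=f(c)$ satisfies
$$v,\dots,f^{m-1}(v)\notin V(r),\qquad f^m(v)\in\overline{V_{c'}(r)},\qquad \frac{r_c^2}{r_{c'}}|Df^m(v)|\le r^{-100}.$$
Condition $(H_r)$ \emph{holds} if it fails at no $c$. It holds automatically for $r\ge L^{-1/200}$, because then all the $D_j$ involved are at least $L$.

\begin{lem}\label{bind}
Let $0<r<1$, and suppose that $(H_s)$ holds for all dyadic $s\ge2r$. Let $d_j\ge r$ for $0\le j<n$, and put $E=\sum_{j=0}^{n-1}(d_j\Delta_{j,n})^{-1}$. Then
\begin{itemize}
\item[i.] $E\le r^{-3}$;
\item[ii.] if $d_n\le r$, then $\Delta_{0,n}\ge1$ and $E\le r^{-1/4}$.
\end{itemize}
\end{lem}
\begin{proof}
We cut the orbit into blocks. A complete block $z_0,\dots,z_q$, with $d=d_0$, will satisfy
\begin{equation}\label{block}
d_j\ge d^{1/40}\ \ (0<j<q),\qquad\Delta_{0,q}\ge2,\qquad\sum_{j<q}(d_j\Delta_{j,q})^{-1}\le\tfrac14d^{-1/4}.
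\end{equation}
If $d\ge L^{-1/4}$, take $q=1$. For $r\ge L^{-1/4}$ only such blocks occur. For smaller $r$ we may assume inductively that the lemma holds for all thresholds at least $r^{1/40}$.

Let $r\le d<L^{-1/4}$. Put $\tau=Kd^2$, and let $q$ be the least index with $\tau A_q>\varsigma$. Let $s$ be the dyadic number in $[d^{1/45},2d^{1/45})$. Then $s\ge2r$ and $s^{-100}>2\varsigma/\tau$. Whenever Lemma \ref{shadow} applies to $y'=f(c)$ up to a visit $j$, condition $(H_s)$ keeps the orbit of $f(c)$ outside $V(s)$ up to that time. So
\begin{equation}\label{away}
d_j+2\tau D_j\ge s .
\end{equation}
For $j<q$ we have $\tau D_j\le\varsigma d_j$, hence $d_j\ge d^{1/40}$. By the induction hypothesis,
\begin{equation}\label{ind}
A_{j-1}\le d^{-3/40}D_j\quad\text{for }j\le q .
\end{equation}

We claim that $\tau D_q\ge d^{1/10}$. If not, (\ref{ind}) gives $\tau(A_{q-1}+D_q)\le2d^{1/40}\le\varsigma/2$. So (\ref{away}) holds for $j=q$, and $d_q\ge d^{1/40}$. But then $\tau A_q\le\varsigma/2+d^{3/40}\le\varsigma$, contradicting the choice of $q$. Thus $\Delta_{0,q}\ge d^{-9/10}/K^2\ge d^{-4/5}$. The sum in (\ref{block}) is at most $d^{-1/5}+d^{-3/40}$, and (\ref{block}) follows.

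Since each block expands by at least $2$, a concatenation of complete blocks has $E\le r^{-1/4}/2$. If $d_n\le r$, then $n$ is not interior to a block. This proves ii.

In general there may be a last, incomplete block, of length $j$ and initial depth $d$ with $r\le d<L^{-1/4}$. By (\ref{ind}), its own quantities satisfy $D_j\ge Ld^{3/40}$ and $\Delta_{0,j}\ge d^{43/40}$. Hence $E\le r^{-1/4}r^{-43/40}+2r^{-83/40}\le r^{-3}$.
\end{proof}

We say that $f$ has its \emph{first failure at $r$} if $(H_r)$ fails and $(H_s)$ holds for $s\ge2r$. For a point $x$ put
$$\alpha_i(x)=\sum_{j<i}\frac{|Df^j(x)|}{\dist(f^j(x),\Crit)} .$$
In the next statement $\kappa$ and $C$ may depend on the frame, including the expansion constants in F1.

\begin{cor}\label{growth}
Let $r$ be dyadic, suppose that $(H_s)$ holds for $s\ge2r$, and let $v=f(c)$ with $c\in\Sigma$.
\begin{itemize}
\item[A.] If $(H_r)$ fails at $c$, at the $n$th visit, then $(2r)^{-100}\le D_n\le r^{-100}$ and $A_{n-1}\le r^{-1/4}D_n$.
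\item[B.] If $r\le s\le1/4$ and $x,\dots,f^{i-1}(x)\notin V(s)\cup B$, then $\alpha_i(x)\le Cs^{-4}|Df^i(x)|$. In particular $f$ is expanding off $V(s)\cup B$.
\item[C.] If $v,\dots,f^{i-1}(v)\notin V(r)\cup B$, then $|Df^i(v)|\ge\kappa\,\alpha_i(v)^{9/10}$ and $\alpha_i(v)\ge\kappa i^{10}$.
\end{itemize}
\end{cor}
\begin{proof}
For A, apply $(H_{2r})$ at the first entry into $\overline{V(2r)}$, and then use Lemma \ref{bind}.ii.

Between visits to $V(1)$ an orbit is expanded and stays away from $\Crit$. So $\alpha_i$ is at most a constant times the sum of $|Df^i|$ and the terms at the visits. Lemma \ref{bind}.i bounds these terms, and the fold at the last visit costs a further factor $C/s$. This gives the inequality in B. Since $\alpha_{i+1}-\alpha_i\ge|Df^i|/2$, exponential growth follows.

For C, let $s\in[r,1/4]$ be maximal such that the orbit segment avoids $V(s)$. If $s<1/4$, the condition $(H)$ at the dyadic number in $(s,2s]$ gives $\alpha_i(v)\ge\kappa s^{-100}$. For $s=1/4$ and $i\ge1$ this is trivial. With B we get the first inequality. Then $\alpha_{i+1}-\alpha_i\ge\kappa\alpha_i^{9/10}$, which gives the second.
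\end{proof}

\subsection{The random map}
Call $f$ \emph{$K$-good} if it has a $(K,L)$-frame, with $L\ge2L_0(2K)$, in which every $(H_r)$ holds. Proposition \ref{acip} below shows that such maps are regular or stochastic.

\begin{thm}[Theorem B]\label{thmB}
Let $p$ be admissible, let $\epsilon$ be as in Section \ref{model}, and let $K$ be as in Proposition \ref{exist}. For every large $k_0$ and every $n\ge n_0(p,\epsilon,k_0)$, the random map with alphabet $\mathcal A_n$ is almost surely $K$-good.
\end{thm}
\begin{proof}
Take $L$ large, then $\Lambda$ from Proposition \ref{exist}, and then $n$ from Theorem \ref{key}. By Lemma \ref{hyp}, almost every $f$ has $(K,L)$-frames with arbitrarily small radii. If $\Sigma(f)$ is empty, $f$ is good. Otherwise, given a frame, choose $k_c$ with $r_c/16<2^{-k_c}\le r_c/8$. The frame is valid whatever the variables of levels $k>k_c$ are. We show that, given $\mathcal F_{\mathbf k}$, all the $(H_r)$ hold with probability at least $1/2$. By Lemma \ref{dens}, applied to the event of not being good, this proves the theorem.

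Fix $c\in\Sigma$ and a dyadic $r<L^{-1/200}$. Take $k$ with $4^{-k}\le r^{100.5}r_c^2<4^{1-k}$, and fix all the variables except $\xi=\xi_{c,k,0}$. This variable moves $f(c)$ with speed $\epsilon_14^{-k}$, and it changes $f$ only inside $V_c(r)$.

Suppose that two values of $\xi$ give a first failure at $r$, occurring at $c$. Let $v,v'$ be the critical values and $m\le m'$ the times of failure. Up to these times the two orbits do not depend on $\xi$. By Corollary \ref{growth}.A, Lemma \ref{shadow} applies with either orbit as reference.

Take $v'$ as reference. Since $f^m(v)\in\overline{V_{c'}(r)}$, the time $m$ is a visit for $v'$, and $f^m(v')\in\overline{V_{c'}(2r)}$. Now take $v$ as reference. We get
$$\tfrac12(2r)^{-100}\,|v-v'|/r_c^2\le3r .$$
So these values of $\xi$ form a set of diameter at most $Cr^{1/2}/\epsilon_1$, with $C$ absolute. The sum of these bounds over $c$ and over dyadic $r<L^{-1/200}$ is below $1/2$ if $L$ is large.
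\end{proof}

\section{Physical measures.}\label{phys}

We use Rychlik's theorem \cite{R}. Let $\hat f$ be an interval map with countably many monotone branches, whose domains cover the complement of a closed null set. Suppose that $\inf|\hat f'|>1$ and that $1/|\hat f'|$, extended by zero, has bounded variation. Then $\hat f$ has finitely many ergodic absolutely continuous invariant probabilities, their densities have bounded variation, and almost every orbit is eventually typical for one of them.

\begin{prop}\label{acip}
Suppose that $f$ has a $(K,L)$-frame, with $L\ge L_0(K)$, in which every $(H_r)$ holds. Then $f$ is regular or stochastic. It has no solenoidal attractor, and for almost every $x$ the set $\omega(x)$ is an attracting cycle or contains an interval.
\end{prop}
\begin{proof}
By $(H_r)$, no point of $\Sigma$ is mapped to $\Sigma$ by a positive iterate. So a cycle outside $B$ avoids some $V(s)$, and it is repelling by Corollary \ref{growth}.B. If $c$ is not attracted, Corollary \ref{growth}.C gives $|Df^i(f(c))|\ge\kappa i^9$. This proves properties A and B of the Introduction.

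Let $c$ be not attracted and put $v=f(c)$. For large $k$ let $J_k$ be a component of $\{2^{-k-1}<|x-c|<2^{-k}\}$. Let $q_k$ be the largest $i$ with $4^{-k}\alpha_i(v)\le\varsigma'$, where $\varsigma'$ is a small constant. By induction on $i\le q_k$, the map $f^i$ has bounded distortion between $v$ and $f(J_k)$, because the variation of $\log|Df^i|$ there is at most $C4^{-k}\alpha_i(v)$. So $\log|Df^{q_k+1}|$ has uniformly bounded variation on $J_k$. Corollary \ref{growth}.C, at $i=q_k$ and $i=q_k+1$, gives
$$q_k\le C2^{k/5},\qquad|Df^{q_k+1}|\ge\kappa2^{-k}4^{9k/10}=\kappa2^{4k/5}\ \text{ on }J_k .$$

Enlarge $B$ to a trap $B'$ containing all attracted critical points. Let $s$ be small. By Lemma \ref{bind}.ii and F1, the derivative of the first landing in $V(s)$ has a lower bound independent of $s$. Choose $N$ so that orbit segments of length $N$ outside $V(s)\cup B'$ expand by $2$.

We define an induced map $\hat f$. Iterate $x$ until it enters $V(s)\cup B'$, but at most $N$ times. If it has not entered, put $\hat f(x)=f^N(x)$. If it has entered $V(s)\setminus B'$, in an interval $J_k$, iterate $q_k+1$ more times. The points that have entered $B'$ form finitely many intervals. Send each of them affinely onto a long auxiliary interval, on which $\hat f$ is the doubling map.

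For small $s$ we have $|\hat f'|\ge2$. There are boundedly many branches for each $k$, so the variation of $1/|\hat f'|$ is at most $C+C\sum_k2^{-4k/5}$. Rychlik's theorem applies. The inducing time is integrable, because the densities are bounded and $\sum_k2^{-k}q_k<\infty$. So each measure of $\hat f$ other than the auxiliary one spreads to an ergodic absolutely continuous probability for $f$, whose density is bounded below on some interval. Almost every point enters $B'$ or is typical for one of these measures. This proves property C and the statement on $\omega(x)$.

Suppose that there were nested cycles of intervals with periods tending to infinity. Each has positive length, so it contains the support of one of our finitely many measures. Hence one support lies in all of them. Their intersection contains no eventually periodic point, so this measure is absolutely continuous. Its density is positive on an interval $A$. A common endpoint of two intervals of a cycle is eventually periodic, so $A$ lies in a single interval of each cycle. By Poincar\'e recurrence some $f^q(A)$ overlaps $A$. Then all the periods divide $q$, a contradiction.
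\end{proof}

\section{Families of multimodal maps.}\label{fam}

\subsection{Stability}
Let $F$ be a $C^1$ family and suppose that $f=F(t,\cdot)$ is $K$-good. We call $t$ \emph{transversal} if
$$\mathcal T_c=\sum_{i\ge0}\frac{\partial_{t_1}F(t,f^i(c))}{Df^i(f(c))}\ne0$$
for every critical point $c$ which is not attracted.

\begin{prop}\label{stable}
Let $F_N$ be $C^2$ families over an open cube, bounded in $C^2$ and converging in $C^1$ to a family $F_*$ of multimodal maps. Suppose that $\partial_x^2F_N\to\partial_x^2F_*$ locally uniformly outside the critical set of $F_*$, and that $1/K\le|\partial_x^2F_N|\le K$ on a fixed neighborhood of this set. Let $Z$ be the set of parameters which are $K$-good and transversal for $F_*$. Then Proposition \ref{acip} applies to $F_N(t,\cdot)$ for all $t\in Z$ outside a set whose measure tends to $0$.
\end{prop}
\begin{proof}
There are countably many possible frame data. So it suffices to fix $t_*\in Z$ and its frame, and to treat the parameters in a small cube $W$ around $t_*$ which are good for $F_*$ with the same data. Write $f_t=F_N(t,\cdot)$. Its critical points are uniformly Lipschitz in $t$.

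For $W$ small and $N$ large, the same radii and trap give a $(2K,L/2)$-frame for $f_t$, $t\in W$, with uniform constants. Indeed, traps and expansion persist under $C^1$ perturbations. For bounded $m$, F3 follows by compactness. For large $m$ its second inequality follows from expansion. For the first, write
$$\frac{D^2f_t^m(x)}{Df_t^m(x)^2}=\sum_{j<m}\frac{f_t''(x_j)}{f_t'(x_j)\,Df_t^{m-j}(x_j)},\qquad x_j=f_t^j(x).$$
By expansion, all but a bounded number of final terms have a uniformly small sum. So this case reduces to that of bounded $m$.

We claim that, after shrinking $W$, for large $N$ and small $r$,
\begin{equation}\label{tail}
\operatorname{Leb}\{t\in W\colon f_t\text{ has its first failure at }r\}\le Cr^{1/2}.
\end{equation}
If $c\in\Sigma$ is attracted at $t_*$, its orbit for nearby maps enters $B$ in bounded time and stays away from $\Sigma$. It causes no failure for small $r$. So suppose that $c$ is not attracted at $t_*$, and that $f_t$ has its first failure at $r$, occurring at $c$ at time $m$.

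Let $t'=t+(\tau,0,\dots,0)\in W$, with $|\tau|\le r^{100.5}$. Let $x_i$ and $x_i'$ be the orbits of the corresponding critical values of $f_t$ and $f_{t'}$. Corollary \ref{growth} and expansion between visits give
$$\alpha_m(x_0)\le Cr^{-100.25},\qquad|Df_t^m(x_0)|\asymp r^{-100},\qquad|Df_t^i(x_0)|\ge\kappa i^9\quad(i\le m).$$
Put $\gamma_0=x_0'-x_0$ and $\gamma_{i+1}=f_{t'}(x_i')-f_t(x_i')$. Then $|\gamma_i|\le C|\tau|$, and
$$x_{i+1}'-x_{i+1}=f_t'(x_i)\Bigl(1+O\Bigl(\frac{|x_i'-x_i|}{\dist(x_i,\Crit)}\Bigr)\Bigr)(x_i'-x_i)+\gamma_{i+1}.$$
Since $|\tau|\alpha_m(x_0)\le Cr^{1/4}$, induction gives $|x_i'-x_i|\le C|\tau||Df_t^i(x_0)|$ for $i\le m$. Consequently
\begin{equation}\label{close}
|x_i'-x_i|\le Cr^{1/4}\dist(x_i,\Crit)\quad(i<m),
\end{equation}
and
$$\frac{x_m'-x_m}{Df_t^m(x_0)}=\sum_{i\le m}\bigl(1+O(r^{1/4})\bigr)\frac{\gamma_i}{Df_t^i(x_0)} .$$
After division by $\tau$, this sum has uniformly small tails. Each fixed term is close to the corresponding term of $\mathcal T_c$ at $t_*$, and $m\to\infty$ as $r\to0$. Hence
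\begin{equation}\label{apart}
|x_m'-x_m|\ge\kappa|\tau|r^{-100}.
\end{equation}

Suppose that $f_{t'}$ also has its first failure at $r$, occurring at $c$ at time $m'$. By symmetry assume $m\le m'$. Then $|x_m'-x_m|\le Cr$. If $m=m'$, both points are within $Cr$ of the same critical point. If $m<m'$, use (\ref{close}) with $t'$ as reference. Now (\ref{apart}) gives $|\tau|\le Cr^{101}$. So in each segment of length $r^{100.5}$ parallel to the first axis, the failing parameters have measure at most $Cr^{101}$. Fubini's theorem gives (\ref{tail}).

Finally, let $t\in W$ be good for $F_*$ with our frame, and fix $r$. By Corollary \ref{growth}.C, a first failure of $F_N(t,\cdot)$ at $r$ occurs at a time bounded independently of $N$. Failure at a given time is a closed condition, so this happens for only finitely many $N$. Therefore the upper limit of the measure of those $t$ where some condition fails is at most $\sum_{s<r}Cs^{1/2}$, summed over dyadic $s$. Let $r\to0$.
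\end{proof}

\subsection{Generic families}
\begin{proof}[Proof of Theorems A and C]
For $\eta>0$ let $\mathcal O_\eta$ be the interior of the set of $C^2$ families for which Proposition \ref{acip} applies on a parameter set of measure at least $1-4\eta$. Families in $\bigcap_j\mathcal O_{1/j}$ satisfy both theorems. So we need only show that each $\mathcal O_\eta$ is dense.

\medskip
\noindent{\it Step I (Polynomial families).} Approximate a given family by a polynomial $P(t,x)$. Within a space of polynomials of bounded large degree, each failure of admissibility lies in one of countably many proper algebraic sets. After adding a small polynomial in $x$, we may assume by Fubini's theorem that $P(t,\cdot)$ is admissible for almost every $t$.

Choose finitely many disjoint closed cubes, of total measure greater than $1-\eta$, near each of which the critical points $c(t)$ are nondegenerate and move smoothly. Take $\epsilon$ small. The bound required of $\epsilon$ in Section \ref{model} and the constant $K$ are uniform on these cubes.

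\medskip
\noindent{\it Step II (Adding the bumps).} Over each cube define $F_\omega(t,\cdot)$ by (\ref{noise}), with $p=P(t,\cdot)$ and $c=c(t)$. We use the same random variables for all $t$, except that
$$\xi_{c,k,0}=\xi_{c,k}'+t_1\zeta_{c,k},$$
where $\xi'$ and $\zeta$ are independent and uniform on $[-1/2,1/2]$. Extend the perturbation to all parameters with a fixed cutoff function in $t$.

Let $F_{\omega,N}$ be the smooth family obtained by keeping the levels $k\le N$. A term of level $k$ has $C^1$ norm $O(\epsilon2^{-k})$ in $(t,x)$. Its second derivatives are $O(\epsilon)$ where $1<2^k|x-c(t)|<4$, and $O(\epsilon4^{-k})$ elsewhere. So
$$\|F_{\omega,N}-P\|_{C^2}\le C\epsilon,$$
with $C$ independent of $\epsilon$, $k_0$, $n$ and $N$. Moreover $F_{\omega,N}\to F_\omega$ in $C^1$.

By Theorem \ref{thmB} we can choose $k_0$, and then $n$, so that $F_\omega(t,\cdot)$ is almost surely $K$-good for all $t$ in a set of measure greater than $1-2\eta$.

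\medskip
\noindent{\it Step III (Transversality).} Fix such a $t$, and condition on all the $a$ and $\xi$. This determines $f=F_\omega(t,\cdot)$. The $\zeta_{c,k}$ remain independent, and almost surely their conditional laws have no atoms. If $c$ is not attracted, $\mathcal T_c$ is an affine function of $\zeta_{c,k}$ with slope
$$\epsilon_14^{-k}\sum_{i\ge0}\frac{\chi\bigl(2^k(f^i(c)-c)\bigr)}{Df^i(f(c))}.$$
By dominated convergence the sum tends to $1$ as $k\to\infty$. So $t$ is almost surely transversal. By Fubini's theorem there is $\omega$ for which the good transversal parameters of $F_\omega$ in the cubes have measure greater than $1-3\eta$.

\medskip
\noindent{\it Step IV (An open set of families).} Let $F_N$ be any $C^2$ families with $\|F_N-F_{\omega,N}\|_{C^2}<1/N$. For large $N$ they satisfy the hypotheses of Proposition \ref{stable} over each cube, with $F_*=F_\omega$. So for large $N$, Proposition \ref{acip} applies to $F_N$ on a set of measure at least $1-4\eta$.

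Since the sequence $F_N$ was arbitrary, for some $N$ the whole ball of radius $1/N$ around $F_{\omega,N}$ has this property. Thus $F_{\omega,N}\in\mathcal O_\eta$. This family is within $C\epsilon$ of $P$, and $\epsilon$ is as small as we wish. Hence $\mathcal O_\eta$ is dense.
\end{proof}

\end{document}
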